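\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{dsfont}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Iterated Gr\"unbaum inequality]{Iterated Gr\"unbaum inequality: the center of gravity method is not optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 52A20, 52A40, 90C25}

\keywords{Gr\"unbaum inequality, log-concave function, cutting plane method}

\begin{abstract}
By Gr\"unbaum's inequality, $T$ successive cuts through the center of mass leave at most the fraction $(1-e^{-1})^T$ of a convex body in $\R^n$. We show that this rate is asymptotically exact for the center of mass, and that no choice of points of depth $e^{-o(n)}$ does better. We then construct another center for which the remaining fraction is at most $C^n\rho^T$, where $C$ and $\rho<1-e^{-1}$ are absolute constants.
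\end{abstract}

\maketitle

\section{Introduction}

Gr\"unbaum \cite{Gr} proved that if the boundary of a half-space $H$ passes through the center of mass of a convex body $K\subset\R^n$, then
$$
|K\cap H|\le\rho_0|K|,\qquad \rho_0=1-e^{-1}=0.632\dots,
$$
where $|\cdot|$ is the volume. For the simplex of large dimension, no other point gives an asymptotically smaller constant.

The same bound holds for log-concave densities \cite{LV}, with equality for the one-sided exponential function. Meyer, Nazarov, Ryabogin and Yaskin \cite{MNRY} found the sharp constant for the restriction of such a density to a line, and Myroshnychenko, Stephen and Zhang \cite{MSZ} did so for sections of convex bodies.

These results concern one cut, whereas the main application of the inequality involves many. Start with a convex body $K_0$. At step $t$ we choose a point $q_t\in K_t$, an opponent chooses a closed half-space $H_t$ with $q_t$ on its boundary, and $K_{t+1}=K_t\cap H_t$. The center of gravity method of Levin \cite{Le} and Newman \cite{Ne} takes for $q_t$ the center of mass of $K_t$, and guarantees $|K_T|\le\rho_0^T|K_0|$. The opponent can always keep a half of the volume, so the number of steps of this method is optimal up to a constant factor (see \cite{NY}, \cite{BO}). Is $\rho_0$ the true rate of the method, and is it the best rate of any method?

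We show that, as $n\to\infty$, the first answer is yes and the second one is no. The \emph{depth} of a point $q$ in $K$ is the minimum of $|K\cap H|/|K|$ over all closed half-spaces $H$ containing $q$. Thus, the center of mass has depth at least $e^{-1}$.

\begin{theorem}\label{deep}
For every $r\in(0,\rho_0)$ there is $c>0$ such that the following holds for all sufficiently large $n$. If $K_0\subset\R^n$ is a simplex and every $q_t$ is chosen to have depth greater than $e^{-cn}$ in $K_t$, then the opponent can ensure that, for every $T$, the body $K_T$ contains a homothetic copy of $K_0$ of volume $n^{-n}r^T|K_0|$.
\end{theorem}

\begin{theorem}\label{main}
There are absolute constants $\rho<\rho_0$ and $C$, and in every dimension a functional $V$ on convex bodies with
$$
|K|\le V(K)\le C^n|K|,
$$
such that every convex body $K\subset\R^n$ has an interior point $q$ satisfying
$$
V(K\cap H)\le\rho\,V(K)
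$$
for every closed half-space $H$ with $q$ on its boundary.
\end{theorem}

Cutting through these points, we get $|K_T|\le C^n\rho^T|K_0|$. In particular, let $f:K_0\to[0,1]$ be a continuous convex function with minimum at $x_*$, and let the cuts be given by its subgradients. If $C\rho^{T/n}<s\le 1$, then some point of $x_*+s(K_0-x_*)$ has been cut off, whence
$$
\min_{t<T}f(q_t)-f(x_*)\le C\rho^{T/n}.
$$
We are not aware of an earlier improvement, uniform in the dimension, of the rate $\rho_0^{T/n}$ obtained in 1965. By Theorem~\ref{deep}, any such improvement must at times use a point at which the opponent is free to remove only an exponentially small part of the volume.

The idea of measuring progress by an affinely invariant quantity other than the volume goes back to the method of inscribed ellipsoids \cite{TKE} and to the volumetric method \cite{Va}, whose proved rates are worse than $\rho_0$. Our $\rho$ comes from a compactness argument. We compute neither its value nor the best possible rate; in the last section we check that for $n\ge2$ the latter exceeds $0.507$. We count only the cuts and make no claim about the cost of finding $q$.

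\section{An example}

Here we prove Theorem~\ref{deep}. The coordinates of a random point of a simplex are almost independent exponential variables. An extremal cut truncates one of them, so it may seem that the opponent will run out of such cuts after $n$ steps. He avoids this by tilting each cut in such a way that it becomes irrelevant as the body shrinks to a vertex.

Write $r=e^{-v}$, so that $v>\log(1/\rho_0)=\int_1^\infty(e^u-1)^{-1}du$. Choose first $\eta\in(0,\frac12)$ and then $\alpha\in(0,\frac14)$ so small that, with $\lambda=1-\eta$,
\begin{equation}\label{par}
\frac1v\int\limits_\lambda^\infty\frac{\lambda(1+\alpha u)}{e^{\lambda u}-1}\,du\le\lambda
\qquad\textrm{and}\qquad
\frac\alpha v\int\limits_0^\infty\frac{u\,du}{e^{\lambda u}-1}\le\frac\eta2 .
\end{equation}
Both integrands are decreasing.

Let $S(x)=x_1+\dots+x_n$ and $K_0=\{x\in[0,\infty)^n:S(x)\le1\}$. Given $q_t$, the opponent finds the index $j=j_t$ of its largest coordinate and answers with
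$$
H_t=\{x:\ S(x)+\alpha n x_j\le b_t\},\qquad b_t=S(q_t)+\alpha n(q_t)_j\ge(1+\alpha)S(q_t).
$$
Put $\ell(x)=-n\log S(x)$ and $y=nx/S(x)$. Under the uniform distribution on $K_0$, the variable $\ell$ has density $e^{-\ell}$ on $[0,\infty)$, while $y$ is independent of $\ell$ and uniform on $\{y\in[0,\infty)^n:S(y)=n\}$. Set
$$
L_t=vt+\frac{\alpha\eta n}2,\qquad c=\frac{\alpha\eta^2}2 .
$$
We claim that $\ell(q_t)\le L_t$ for all $t$.

Suppose that this is known for all indices $i<t$. In the new variables, $H_i$ is given by $y_{j_i}\le r_i(\ell)$, where $r_i(\ell)=(b_ie^{\ell/n}-1)/\alpha$. We have $r_i'=(1+\alpha r_i)/(\alpha n)$ and, for $\ell\ge vt$,
$$
r_i(\ell)\ge1+\frac{(1+\alpha)(\ell-L_i)}{\alpha n}\ge\lambda+\frac{v(t-i)}{\alpha n}.
$$
Comparing sums with the integrals in (\ref{par}), we obtain for such $\ell$ that
\begin{equation}\label{sums}
\sum_{i<t}\frac{\lambda r_i'}{e^{\lambda r_i}-1}\le\lambda
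\qquad\textrm{and}\qquad
\sum_{i<t}\frac{r_i}{e^{\lambda r_i}-1}\le\frac{\eta n}2 .
\end{equation}

Let $R_j\in(0,\infty]$ be the smallest of the numbers $r_i$ with $j_i=j$, and let $\pi$ be the probability that $y_j\le R_j$ for all $j$. Fix $j$. As a function of $R_j$, the probability $\pi$ is proportional to $\int_0^{R_j}F(n-u)\,du$, where $F$ is the convolution of the functions $\mathds{1}_{[0,R_k]}$, $k\ne j$. The function $F(s)e^{-\lambda s}$ is log-concave, and is proportional to the density of a sum of $n-1$ independent truncated exponential variables. This sum has variance at most $n/\lambda^2$ and, by (\ref{sums}), its mean is
$$
\sum_{k\ne j}\Big(\frac1\lambda-\frac{R_k}{e^{\lambda R_k}-1}\Big)\ge(n-1)(1+\eta)-\frac{\eta n}2 .
$$
The mode of a unimodal density lies within $\sqrt3$ standard deviations of its mean \cite{JR}. Hence, for large $n$, the function $F(s)e^{-\lambda s}$ is non-decreasing on $(-\infty,n]$ and positive on $(0,n]$. It follows that $\pi>0$ and
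$$
\frac{\partial\log\pi}{\partial R_j}=\frac{F(n-R_j)}{\int_0^{R_j}F(n-u)\,du}\le\frac\lambda{e^{\lambda R_j}-1}.
$$

Now regard $\pi$ as a function of $\ell\ge vt$. It is locally Lipschitz, and (\ref{sums}) gives $(\log\pi)'\le\lambda$ almost everywhere. Under the uniform distribution on $K_t$, the density of $\ell$ is proportional to $e^{-\ell}\pi(\ell)$, so its logarithmic derivative on $[vt,\infty)$ is at most $-\eta$. Therefore,
$$
|K_t\cap\{\ell\ge L_t\}|\le e^{-\eta(L_t-vt)}|K_t\cap\{\ell\ge vt\}|\le e^{-cn}|K_t|.
$$
The set on the left is cut from $K_t$ by a half-space, so it does not contain $q_t$. The claim is proved.

Thus, $K_T$ contains $(1+\alpha n)^{-1}e^{-L_T/n}K_0$. Since $(1+\alpha n)e^{\alpha\eta/2}\le n$ for large $n$, Theorem~\ref{deep} follows.

\section{The one-dimensional case}

The proof of Theorem~\ref{main} needs two facts about the line. From now on, $\zeta$ has density $e^{-u}$ on $[0,\infty)$, the variable $\zeta^-$ is $\zeta$ conditioned on $\zeta\le1$, and $\xi$ is an independent standard Gaussian variable with density $\varphi$ and distribution function $\Phi$.

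The first fact is a stable form of Gr\"unbaum's inequality. It matters that only the tail, and not the density, is assumed to be log-concave. The bound $e^{-1}$ is classical in this generality \cite{BM}; for stability in the case of convex bodies, see \cite{Groe}.

\begin{lemma}\label{stab}
Let $Y$ be a bounded random variable with mean $m\ge0$ whose tail $G(t)=\Prob(Y>t)$ is continuous and log-concave. Write $G(0)=e^{\tau-1}$. Then $\tau\ge0$. If $\tau\le\frac1{12}$, then there are $\sigma>0$ and a coupling of $Y$ with $\zeta$ such that
$$
\frac m\sigma\le\tau\qquad\textrm{and}\qquad\E\Big|\frac Y\sigma-(\zeta-1)\Big|\le4\tau .
$$
\end{lemma}

\begin{proof}
We have $Y=\psi(\zeta)$, where $\psi:(0,\infty)\to\R$, the inverse of $-\log G$, is concave and strictly increasing. Let $\sigma>0$ be the slope of a supporting line of $\psi$ at $1$. Then
$$
\psi(u)=\psi(1)+\sigma\big(u-1-g(u)\big),
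$$
where $g\ge0$ is convex and $g(1)=0$. With $d=\E g(\zeta)$, we get $\psi(1)=m+\sigma d\ge0$, so $\tau\ge0$.

Let $\tau\le\frac1{12}$. By convexity, $g(1-\tau)\le2\tau g(\frac12)$ and $d\ge(1-e^{-1/2})g(\frac12)$, so $g(1-\tau)\le6\tau d\le d/2$. The equation $\psi(1-\tau)=0$ reads $m/\sigma+d=\tau+g(1-\tau)$. Hence $m/\sigma+d/2\le\tau$. It remains to note that $Y/\sigma-(\zeta-1)=m/\sigma+d-g(\zeta)$.
\end{proof}

The second fact is a computation. Let $h$ be the differential entropy, and put
$$
\Delta_s(Y)=h(Y+s\xi)-h(Y),\qquad c_0=\int\limits_{-\infty}^\infty\Phi\log\frac1\Phi .
$$
If $Y$ has density $Me^{-x}$ on $[0,b]$, where $0<b\le\infty$, then $Y+s\xi$ has density $Me^{-x+s^2/2}\Psi(x)$ with $\Psi(x)=\Phi(\frac xs-s)-\Phi(\frac{x-b}s-s)$. Therefore,
$$
\Delta_s(Y)=-\frac{s^2}2+Me^{s^2/2}\int\limits_{-\infty}^\infty e^{-x}\Psi\log\frac1\Psi\,dx=c_0M(1+e^{-b})s+o(s)
$$
as $s\to0$ (substitute $x=su$ for $x<b/2$ and $x=b+su$ for $x>b/2$, and use dominated convergence). So $\Delta_s(\zeta)\sim c_0s$ and $\Delta_s(\zeta^-)\sim\frac{e+1}{e-1}c_0s$. Define
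$$
D_a(\sigma)=\Delta_{a/\sigma}(\zeta^-)-\Delta_{1/\sigma}(\zeta)-\frac{0.99\,c_0}{(e-1)\sigma}.
$$
As $\sigma\to\infty$, the ratio $\sigma D_a(\sigma)/c_0$ tends to $0.587\dots$ for $a=1$ and to $-0.494\dots$ for $a=\frac12$.

We now fix an absolute constant $\delta\in(0,\frac12)$ so small that
\begin{equation}\label{D}
D_1(\sigma)\le0.6\,\frac{c_0}\sigma\quad\textrm{and}\quad D_{1/2}(\sigma)\le-0.48\,\frac{c_0}\sigma\qquad\textrm{if }\ \sigma^2\ge\frac1\delta-1,
\end{equation}
and that, for every measurable $w:\R\to[0,1]$,
\begin{equation}\label{ac}
\int\limits_{-\infty}^\infty w\varphi\ge1-\delta\quad\textrm{implies}\quad\int\limits_{-\infty}^\infty w(s)\,\Phi(-s)\log\frac1{\Phi(-s)}\,ds\ge0.99\,c_0 .
\end{equation}
The second condition can be met because the weight on the right defines a finite measure that is absolutely continuous with respect to $\varphi(s)\,ds$.

We shall also use the Fisher information
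$$
J(Y)=\sup_{\chi\in C_c^\infty(\R)}\E\big(2\chi'(Y)-\chi(Y)^2\big),
$$
which equals $\int (f')^2/f$ when $Y$ has a smooth positive density $f$. It is lower semicontinuous under convergence in distribution, and it satisfies the Cram\'er--Rao inequality $J(Y)\Var Y\ge1$ and de Bruijn's identity $\frac d{ds}\Delta_s(Y)=sJ(Y+s\xi)$.

\section{Replacing the volume}

Let $\varepsilon\in(0,\frac12)$ be another absolute constant, to be chosen last, and let $\beta=1-\varepsilon$. For a positive definite matrix $A$, denote by $\gamma_A$ the centered Gaussian density with covariance $A$. Put
$$
p_{K,A}=\mathds{1}_K*\gamma_A,\qquad I(K,A)=\int\limits_{\R^n}p_{K,A}^{\,\beta},
$$
and define $V(K)$ by
\begin{equation}\label{V}
V(K)^{1-\varepsilon\delta}=\min_A\frac{I(K,A)}{(\det A)^{\varepsilon\delta/2}} .
\end{equation}
Informally, $V$ is the volume increased by a small premium for a large boundary, and the minimization plays the role of Petty's minimal surface position \cite{Pe}. An exponential direction earns a larger premium than a truncated one, so an extremal cut makes the opponent lose a part of it.

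The minimum is attained. Indeed, $I(K,A)\ge|K|\,\|p_{K,A}\|_\infty^{-\varepsilon}$. If $a_1^2,\dots,a_n^2$ are the eigenvalues of $A$ and $R$ is the diameter of $K$, then $\|p_{K,A}\|_\infty\le\prod_i\min(1,R/a_i)$. Hence the quotient in (\ref{V}) is at least $|K|\prod_i\max(1,a_i/R)^\varepsilon a_i^{-\varepsilon\delta}$, which tends to infinity when $A$ leaves all compact sets of positive definite matrices.

A change of variables shows that an invertible affine map multiplies $V$ by the same factor as the volume. Next,
$$
\|p_{K,A}\|_\infty\le\min\big(1,|K|(\det A)^{-1/2}\big)\le|K|^\delta(\det A)^{-\delta/2},
$$
which gives $V(K)\ge|K|$.

For the reverse bound we use Milman's theorem (see \cite{MP}): every convex body in $\R^n$ can be covered by $C_1^n$ translates of an ellipsoid of the same volume. A ball of volume $1$ can be covered by $C_2^n$ unit cubes. Thus, some affine image $K'$ of $K$ of volume $1$ is covered by $(C_1C_2)^n$ unit cubes. Since $u\mapsto u^\beta$ is subadditive,
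$$
I(K',\Id)\le(C_1C_2)^nI([0,1]^n,\Id)\le C_3^n,
$$
and so $V(K)\le C^n|K|$. All these constants are absolute.

Finally, let $A_a$ be the diagonal matrix with entries $a^2,1,\dots,1$. For any convex body $L$, the function $p=p_{L,A_a}$ satisfies $\partial_ap=a\,\partial_1^2p$. It has Gaussian decay, and its logarithmic derivatives grow at most polynomially, which justifies all integrations by parts below. If $Z$ has density $\nu=p^\beta/I(L,A_a)$, then
\begin{equation}\label{heat}
\frac d{da}\log I(L,A_a)=\varepsilon\beta a\,\E\big(\partial_1\log p(Z)\big)^2=\frac{\varepsilon a}\beta\int\limits_{\R^n}\frac{(\partial_1\nu)^2}\nu\ge\varepsilon aJ(Z_1).
\end{equation}
The last step is the Cauchy--Schwarz inequality in the variables $z_2,\dots,z_n$.

\section{The new center}

Given $K$, take a matrix $A$ attaining the minimum in (\ref{V}), and let $q$ be the center of mass of the function $p_{K,A}^{\,\beta}$. Let $H$ be a half-space with $q$ on its boundary. After an affine map we may assume that
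$$
A=\Id,\qquad q=0,\qquad H=\{x:x_1\le0\}.
$$
Write $p=p_{K,\Id}$, and let the pair $(X,Z)$ have density
$$
\frac{\mathds{1}_K(x)\,\gamma_{\Id}(z-x)\,p(z)^{-\varepsilon}}{I(K,\Id)} .
$$
Then the density of $Z$ is proportional to $p^\beta$, and
$$
\nabla\log p(Z)=\E(X|Z)-Z,\qquad\partial_1^2\log p(Z)=\Var(X_1|Z)-1 .
$$
Since $\E\nabla\log p(Z)=0$, we have $\E X=\E Z=q$. In particular, $q$ is an interior point of $K$.

The function $a\mapsto\log I(K,A_a)-\varepsilon\delta\log a$ has a minimum at $a=1$. By (\ref{heat}),
\begin{equation}\label{opt}
\beta\,\E\big(\partial_1\log p(Z)\big)^2=\delta\qquad\textrm{and}\qquad J(Z_1)\le\delta .
\end{equation}
One more integration by parts gives $\E\,\partial_1^2\log p(Z)=-\delta$, that is,
\begin{equation}\label{var}
\E\Var(X_1|Z)=1-\delta .
\end{equation}

The vector $X$ need not be log-concave, and in high dimension it may be very far from uniform on $K$. However, the factor $p^{-\varepsilon}$ has little effect in any one direction. Given $X$ and $Z_2,\dots,Z_n$, the variable $W=Z_1-X_1$ has density proportional to $p^{-\varepsilon}$ with respect to the standard Gaussian measure. By the Gaussian logarithmic Sobolev inequality (see \cite{BGL}) and (\ref{opt}), the mean relative entropy of this conditional law is at most
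$$
\frac{\varepsilon^2}2\,\E\big(\partial_1\log p(Z)\big)^2\le\varepsilon^2 .
$$
Pinsker's inequality now bounds the total variation distance:
\begin{equation}\label{tv}
d_{TV}\big((X_1,W),(X_1,\xi)\big)\le\varepsilon .
\end{equation}

\section{The comparison variable}

Put $P_t=\Prob(X_1>t\,|\,Z)$ and
$$
G(t)=\E P_t^{\,\beta}=\frac1{I(K,\Id)}\int\limits_{\R^n}\Big(\int\limits_{K\cap\{x_1>t\}}\gamma_{\Id}(z-x)\,dx\Big)^\beta dz .
$$
Marginals of log-concave functions are log-concave \cite{Pr}. Applying this twice, we see that $G$ is log-concave. It is also continuous, and it is the tail of a bounded random variable $Y$. Since $0\le u^\beta-u\le\varepsilon$ on $[0,1]$,
\begin{equation}\label{close}
0\le\Prob(Y>t)-\Prob(X_1>t)\le\varepsilon\qquad\textrm{for all }t .
\end{equation}

We claim that
\begin{equation}\label{mean}
m=\E Y\ge0.99\,c_0\,\varepsilon .
\end{equation}
Indeed, $\E X_1=0$ and $u^\beta-u\ge\varepsilon u\log\frac1u$, so
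$$
m=\E\int\limits_{-\infty}^\infty(P_t^{\,\beta}-P_t)\,dt\ge\varepsilon\,\E\int\limits_{-\infty}^\infty P_t\log\frac1{P_t}\,dt .
$$
Given $Z=z$, the density of $X_1$ is $\varphi$ times a log-concave function. By the one-dimensional case of Caffarelli's contraction theorem \cite{Ca}, this conditional law is that of $\Theta_z(\xi)$, where $\Theta_z$ is increasing and $1$-Lipschitz. Let $w(s)=\E\,\Theta_Z'(s)\in[0,1]$. The Gaussian Poincar\'e inequality and (\ref{var}) give
$$
1-\delta\le\E\int\limits_{-\infty}^\infty(\Theta_Z')^2\varphi\le\int\limits_{-\infty}^\infty w\varphi .
$$
The substitution $t=\Theta_Z(s)$ turns $P_t$ into $\Phi(-s)$, so (\ref{mean}) follows from (\ref{ac}).

\section{A nearly extremal cut}

To estimate $V(K\cap H)$, we shall try only two matrices in (\ref{V}), namely, $A_1$ and $A_{1/2}$. Let
$$
Q(a)=\frac{I(K\cap H,A_a)}{I(K,\Id)}\,a^{-\varepsilon\delta},\qquad\textrm{so that}\qquad\Big(\frac{V(K\cap H)}{V(K)}\Big)^{1-\varepsilon\delta}\le Q(a).
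$$
It is enough to find $\varepsilon$ such that, for all $n$, $K$ and $H$,
\begin{equation}\label{goal}
\min\big(Q(1),Q(\tfrac12)\big)\le\rho_0\,e^{0.4\,\varepsilon\delta}.
\end{equation}
Indeed, $\rho_0e^{0.4}<1$, so Theorem~\ref{main} will then hold with
$$
\rho=\rho_0\,\big(\rho_0e^{0.4}\big)^{\varepsilon\delta/(1-\varepsilon\delta)}<\rho_0 .
$$

Suppose that there is no such $\varepsilon$. Take a sequence of counterexamples to (\ref{goal}), in arbitrary dimensions, with $\varepsilon\to0$. All limits in this section and the next one are taken along this sequence or its subsequences.

Since $Q(1)=\E(1-P_0)^\beta$, we have
\begin{equation}\label{Q1}
Q(1)=1-G(0)+\varepsilon\,\E\,\mathcal H_\varepsilon(P_0),\qquad\mathcal H_\varepsilon(u)=\frac{u^\beta+(1-u)^\beta-1}\varepsilon .
\end{equation}
The functions $\mathcal H_\varepsilon$ do not exceed $1$ and converge uniformly on $[0,1]$ to $\mathcal H(u)=-u\log u-(1-u)\log(1-u)$. As $Q(1)>\rho_0$, we get $G(0)\le e^{-1}+\varepsilon$. Thus, Lemma~\ref{stab} applies to $Y$ with $\tau\to0$, and provides a scale $\sigma=\sigma_\varepsilon$. By the lemma, (\ref{close}) and (\ref{tv}),
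\begin{equation}\label{lim}
\Big(\frac{X_1}{\sigma_\varepsilon},\,W\Big)\to(\zeta-1,\,\xi)\qquad\textrm{in distribution}.
\end{equation}
Also, $G(0)\ge e^{-1}(1+\tau)\ge e^{-1}(1+m/\sigma_\varepsilon)$. Together with (\ref{mean}) and (\ref{Q1}), this yields
\begin{equation}\label{Q1b}
\frac1\varepsilon\log\frac{Q(1)}{\rho_0}\le\frac{\E\,\mathcal H(P_0)}{\rho_0}-\frac{0.99\,c_0}{(e-1)\sigma_\varepsilon}+o(1).
\end{equation}

Let $B=\mathds{1}_{\{X_1\le0\}}$. The number $\E\,\mathcal H(P_0)$ is the conditional entropy of $B$ given $Z$. For every real function $U$ of $Z$, it is at most the conditional entropy of $B$ given $U$, which is
$$
\inf_\theta\,\E\big[-B\log\theta(U)-(1-B)\log(1-\theta(U))\big].
$$
Here $\theta$ runs over the continuous functions with values in a compact subinterval of $(0,1)$. Hence, the last quantity is upper semicontinuous under convergence of $(B,U)$ in distribution.

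If $\sigma_\varepsilon\to\infty$, take $U=Z_1/\sigma_\varepsilon$. By (\ref{lim}), the pair $(B,U)$ tends to $(\mathds{1}_{\{\zeta\le1\}},\zeta-1)$, whose second component determines the first. So $\E\,\mathcal H(P_0)\to0$, and (\ref{Q1b}) contradicts the failure of (\ref{goal}).

We may therefore assume that $\sigma_\varepsilon\to\sigma\in[0,\infty)$. Then $Z_1$ tends to $\sigma(\zeta-1)+\xi$. By (\ref{opt}), this limit has Fisher information at most $\delta$, so the Cram\'er--Rao inequality gives
\begin{equation}\label{wide}
\sigma^2\ge\frac1\delta-1 .
\end{equation}
Take $U=Z_1$, and write $B_*=\mathds{1}_{\{\zeta\le1\}}$. Since $B_*$ is a function of $\zeta$, its conditional entropy given $\sigma\zeta+\xi$ equals
$$
\big[h(\sigma\zeta+\xi\,|\,B_*)-h(\sigma\zeta\,|\,B_*)\big]-\big[h(\sigma\zeta+\xi)-h(\sigma\zeta)\big].
$$
Conditioned on $\zeta>1$, the variable $\zeta$ is a translate of itself, so this expression is $\rho_0\big(\Delta_{1/\sigma}(\zeta^-)-\Delta_{1/\sigma}(\zeta)\big)$. Now (\ref{Q1b}) becomes
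\begin{equation}\label{first}
\limsup\frac1\varepsilon\log\frac{Q(1)}{\rho_0}\le D_1(\sigma).
\end{equation}

\section{Narrowing the Gaussian}

For $a\in[\frac12,1]$, let $Z^a$ have density proportional to $p_{K\cap H,A_a}^{\,\beta}$. We have $p_{K\cap H,A_a}=k_a\,p$, where
$$
k_a(Z)=\E\Big(B\,\frac{\varphi(W/a)}{a\,\varphi(W)}\,\Big|\,Z\Big)\in[0,2].
$$
Since $|u^\beta-u|\le2\varepsilon$ on $[0,2]$, it follows from (\ref{lim}) that, for every bounded continuous $\chi$,
\begin{multline*}
\E\big[\chi(Z_1)k_a(Z)^\beta\big]=\E\Big[\chi(X_1+W)\,B\,\frac{\varphi(W/a)}{a\,\varphi(W)}\Big]+o(1)\\
\to\rho_0\,\E\,\chi\big(\sigma(\zeta^--1)+a\xi\big).
\end{multline*}
In other words, $Z_1^a$ tends in distribution to $\sigma(\zeta^--1)+a\xi$.

Apply (\ref{heat}) with $L=K\cap H$ and integrate in $a$. Fatou's lemma, the lower semicontinuity of $J$ and de Bruijn's identity give
\begin{multline*}
\liminf\frac1\varepsilon\log\frac{I(K\cap H,A_1)}{I(K\cap H,A_{1/2})}\ge\int\limits_{1/2}^1aJ(\sigma\zeta^-+a\xi)\,da\\
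=\Delta_{1/\sigma}(\zeta^-)-\Delta_{1/(2\sigma)}(\zeta^-).
\end{multline*}
Combining this with (\ref{first}), we obtain
\begin{equation}\label{second}
\limsup\frac1\varepsilon\log\frac{Q(1/2)}{\rho_0}\le D_{1/2}(\sigma)+\delta\log2 .
\end{equation}

Since (\ref{goal}) fails, the left hand sides of (\ref{first}) and (\ref{second}) are at least $0.4\,\delta$. By (\ref{wide}) and (\ref{D}),
$$
0.4\,\delta\le0.6\,\frac{c_0}\sigma\qquad\textrm{and}\qquad0.4\,\delta\le\delta\log2-0.48\,\frac{c_0}\sigma .
$$
The first inequality says that $c_0/\sigma\ge\frac23\delta$. The second one then gives $\log2\ge0.72$, which is false. This proves (\ref{goal}), and with it Theorem~\ref{main}.

\section{The rate one half is impossible}

It remains to check that no choice of points achieves the rate $0.507$ when $n\ge2$. Every convex body contains a product of a triangle and a cube, and the opponent can play in the first factor, so we may take $n=2$. He can keep any convex part of the current body that does not have our point in its interior.

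Start with a triangle of area $1$. The three trapezoids on which one barycentric coordinate is at most $\frac13$ have no common interior point, so he can keep one of them. Its area is $\frac59$. In each of the next four moves he bisects the area by a line parallel to the bases and keeps one half. This leaves a trapezoid of area $\frac5{144}$ whose bases have ratio at most $\sqrt{69}/8$. In the sixth move he splits it by a diagonal and keeps a triangle of area at least
$$
\frac5{144}\cdot\frac8{8+\sqrt{69}}>0.017>0.507^6 .
$$
Then he repeats the procedure. Thus, for every $n\ge2$, the best rate lies between $0.507$ and the absolute constant $\rho<1-e^{-1}$.

\begin{thebibliography}{MNRY}

\bibitem[BGL]{BGL} D.~Bakry, I.~Gentil and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem[BM]{BM} R.~E.~Barlow and A.~W.~Marshall, \emph{Bounds for distributions with monotone hazard rate, I}, Ann. Math. Statist. \textbf{35} (1964), 1234--1257.

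\bibitem[BO]{BO} A.~Basu and T.~Oertel, \emph{Centerpoints: a link between optimization and convex geometry}, SIAM J. Optim. \textbf{27} (2017), 866--889.

\bibitem[Ca]{Ca} L.~A.~Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

\bibitem[Groe]{Groe} H.~Groemer, \emph{Stability theorems for two measures of symmetry}, Discrete Comput. Geom. \textbf{24} (2000), 301--311.

\bibitem[Gr]{Gr} B.~Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. \textbf{10} (1960), 1257--1261.

\bibitem[JR]{JR} N.~L.~Johnson and C.~A.~Rogers, \emph{The moment problem for unimodal distributions}, Ann. Math. Statist. \textbf{22} (1951), 433--439.

\bibitem[Le]{Le} A.~Yu.~Levin, \emph{On an algorithm for the minimization of convex functions}, Soviet Math. Dokl. \textbf{6} (1965), 286--290.

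\bibitem[LV]{LV} L.~Lov\'asz and S.~Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms \textbf{30} (2007), 307--358.

\bibitem[MNRY]{MNRY} M.~Meyer, F.~Nazarov, D.~Ryabogin and V.~Yaskin, \emph{Generalized Gr\"unbaum inequality}, arXiv:1706.02373; published as \emph{Gr\"unbaum-type inequality for log-concave functions}, Bull. London Math. Soc. \textbf{50} (2018), 745--752.

\bibitem[MP]{MP} V.~D.~Milman and A.~Pajor, \emph{Entropy and asymptotic geometry of non-symmetric convex bodies}, Adv. Math. \textbf{152} (2000), 314--335.

\bibitem[MSZ]{MSZ} S.~Myroshnychenko, M.~Stephen and N.~Zhang, \emph{Gr\"unbaum's inequality for sections}, J. Funct. Anal. \textbf{275} (2018), 2516--2537.

\bibitem[NY]{NY} A.~S.~Nemirovsky and D.~B.~Yudin, \emph{Problem complexity and method efficiency in optimization}, Wiley, 1983.

\bibitem[Ne]{Ne} D.~J.~Newman, \emph{Location of the maximum on unimodal surfaces}, J. Assoc. Comput. Mach. \textbf{12} (1965), 395--398.

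\bibitem[Pe]{Pe} C.~M.~Petty, \emph{Surface area of a convex body under affine transformations}, Proc. Amer. Math. Soc. \textbf{12} (1961), 824--828.

\bibitem[Pr]{Pr} A.~Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci. Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem[TKE]{TKE} S.~P.~Tarasov, L.~G.~Khachiyan and I.~I.~Erlikh, \emph{The method of inscribed ellipsoids}, Soviet Math. Dokl. \textbf{37} (1988), 226--230.

\bibitem[Va]{Va} P.~M.~Vaidya, \emph{A new algorithm for minimizing convex functions over convex sets}, Math. Programming \textbf{73} (1996), 291--341.

\end{thebibliography}

\end{document}
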